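\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\reg}{\mathrm{reg}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

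\begin{document}

\title{Killing Tensors on Symmetric Spaces via Flat Connections and Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Killing tensors of all degrees on simply-connected Riemannian symmetric spaces without Euclidean factor. They form the normalization of the algebra generated by the Killing vector fields, and we compute their dimension in each degree. We then decide on which spaces every Killing tensor is a polynomial in Killing vector fields. Up to duality, the irreducible exceptions are the quaternionic Grassmannians $\Sp(p+q)/\Sp(p)\Sp(q)$ with $|p-q|\geq 2$ and five exceptional spaces. Finally, we show that in degree $2$ the only exceptions are $\mathbb{HP}^n$ $(n\geq 3)$, $\mathbb{OP}^2$, $E_6/F_4$ and their duals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Jacobi and St\"ackel, first integrals which are polynomial in the velocities have been a principal tool for understanding geodesic flows. The linear integrals are the Killing vector fields, and those of higher degree are the \emph{Killing tensors}. Every polynomial in Killing vector fields is a Killing tensor, and such tensors are called \emph{decomposable}. The others are the hidden symmetries of the metric, the best known being Carter's constant for the Kerr spacetime.

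On spaces of constant curvature all Killing tensors are decomposable \cite{Tak83,Tho86}, and the same holds on complex projective spaces \cite{ST85,Eas23}. The question whether this persists on all symmetric spaces appears in the problem list \cite{BMMT18}. Matveev and Nikolayevsky showed that it does not, by finding indecomposable quadratic Killing tensors on $\mathbb{HP}^n$, $n\geq 3$, and on $\mathbb{OP}^2$ \cite{MN24}. Eastwood and Leistner added the space $E_6/F_4$ \cite{EL}. These examples leave two problems: to describe the Killing tensors of a symmetric space, and to find the spaces on which they are all decomposable. Reducible spaces are treated in \cite{MN25}. For irreducible spaces, the results known to us are confined either to degree $2$ or to rank one.

In this article we solve both problems, in every degree and every rank. Our first step resembles the method which Agricola and Hofmann \cite{AH23}, following Friedrich and Kath \cite{FK90}, applied to spinors on $3$-$(\alpha,\delta)$-Sasaki manifolds. They produce solutions of an overdetermined equation from two ingredients: a connection made flat by an algebraic correction term, and a linear condition imposed for every tangent vector. In the homogeneous case they then carry solutions from a compact space to its non-compact dual. We use the correction $\pi(x)$, where $\pi$ is a representation of the isometry algebra and $x$ is a tangent vector, together with the condition $\pi(x)v=0$. Every Killing tensor arises in this way. The condition is unaffected by duality, so we may study all Killing tensors by means of the Iwasawa decomposition, which exists only on the non-compact side.

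The article is organized around the following results:
\begin{itemize}
\item In \S\ref{sec:connection} we reduce the Killing equation to a linear condition on equivariant polynomials, and deduce that dual spaces have the same complexified algebra of Killing tensors (Theorem \ref{thm:duality}).
\item In \S\ref{sec:algebra} we prove that this algebra is the normalization of the algebra of decomposable tensors. It is free over the parallel tensors, and its quotient by those of positive degree is the normalized coordinate ring of a nilpotent orbit closure $\overline{\Orb}$. We obtain a formula for the dimension in each degree, and generators of degree at most the dimension of the space (Theorem \ref{thm:structure}).
\item Section \ref{sec:classification} contains the classification. All Killing tensors are decomposable if and only if $\overline{\Orb}$ is normal, and we list the spaces for which this fails (Theorem \ref{thm:classification}). In particular there are no hidden symmetries of any degree on compact simple Lie groups or on real and complex Grassmannians.
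\item Lastly, in \S\ref{sec:quadratic} we show that the three kinds of spaces mentioned above, with their duals, are the only irreducible ones carrying indecomposable quadratic Killing tensors (Theorem \ref{thm:quadratic}).
\end{itemize}

Several ideas in the proofs come from invariant theory. The normalized image of the moment map of a cotangent bundle is a central object in Knop's work \cite{Kno90,Kno94}, and \S\ref{sec:algebra} should be read as identifying it with the algebra of Killing tensors. The deformation of a nilpotent orbit used there is standard in the theory of sheets \cite{BK79,Bro98}. Gradients of invariants were used to detect non-normality by Richardson \cite{Ric87}, and four of our exceptions are the spaces singled out by Helgason \cite{Hel92}. The invariance of the problem under duality was already observed by Matveev and Nikolayevsky.

\section{Preliminaries}

Our references are \cite{Hel78} for symmetric spaces, \cite{Ara62} for Satake diagrams, and \cite{CM93} for nilpotent orbits. Throughout, $X$ is a simply-connected Riemannian symmetric space without Euclidean factor.

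\subsection{Killing Tensors}
We regard a symmetric covariant tensor field of degree $d$ as a function on $TX$ which is a homogeneous polynomial of degree $d$ on each fibre.

\begin{definition}
Such a function is a \emph{Killing tensor} if it is invariant under the geodesic flow. We write $\K=\bigoplus_d\K_d$ for the algebra of complex-valued Killing tensors, $\D\subseteq \K$ for the subalgebra generated by $\K_1$, and $R\subseteq\K$ for the subalgebra of parallel tensors. Elements of $\D$ are called \emph{decomposable}.
\end{definition}

Each $\K_d$ is finite-dimensional (see e.g.\ \cite{Wol98}). A real Killing tensor in $\D$ is a real polynomial in real Killing vector fields, as one sees by taking real parts. Thus nothing is lost by complexifying. A subscript $+$ on a graded algebra denotes its ideal spanned by the elements of positive degree.

\subsection{Symmetric Spaces and their Complexifications}
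Let $\g_0=\kk_0\oplus\p_0$ be the semisimple Lie algebra of Killing fields. Write $X=G_0/K_0$ with $G_0$ simply-connected and $K_0$ connected. Then $TX=G_0\times_{K_0}\p_0$, and the geodesic flow is
\[
[g,x]\longmapsto[g\exp(tx),x].
\]
The metric on $\p_0$ extends to a non-degenerate invariant form $b$ on $\g_0$, and $\K_1$ is spanned by the functions $[g,x]\mapsto b(\xi,\Ad(g)x)$, $\xi\in\g_0$. The dual space is obtained by replacing $\g_0$ with $\kk_0\oplus i\p_0$.

Let $\g=\kk\oplus\p$ be the complexification and $\theta$ its involution. Let $G$ be the simply-connected complex group of $\g$, so that $K:=G^\theta$ is connected. Since $\kk_0$ is the holonomy algebra, $R=\C[\p]^K$.

Dualizing the compact factors of $X$ gives a real form $\g_\R=\kk_0\oplus\p_\R$ for which $\theta$ is a Cartan involution. Choose an Iwasawa decomposition $\g_\R=\kk_0\oplus\fa_\R\oplus\n_\R$, and let $\fa,\n$ be the complexifications. Put
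\[
r:=\dim\fa,\qquad m:=\dim\n=\dim X-r,\qquad L:=Z_G(\fa),\qquad Q:=L\exp(\n).
\]
The group $L$ is connected and equals $Z_K(\fa)\exp(\fa)$, and $Q$ is parabolic with Lie algebra $\q$. We have $\dim G/Q=m$ and $\dim G/L=2m$. Let $W=N_K(\fa)/Z_K(\fa)$ be the Weyl group of the restricted roots, and let $\fa^{\reg}$ be the complement of their kernels.

We also fix a Cartan subalgebra $\h\supseteq\fa$ and a system of positive roots containing the set $\Delta(\n)$ of roots of $\n$. We denote by $\rho$ half the sum of the positive roots. A simple root is \emph{black} if it vanishes on $\fa$, and \emph{white} otherwise. The white roots restrict to simple restricted roots.

\begin{proposition}[\cite{KR71,Kos63}]\label{prop:KR}\leavevmode
\begin{enumerate}[(i)]
\item Restriction identifies $R$ with $\C[\fa]^W$. This is a polynomial algebra on generators of degrees $d_1,\dots,d_r\geq 2$, and $\sum(d_i-1)$ is the number of reflections in $W$.
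\item The map $K\times_{N_K(\fa)}\fa^{\reg}\to\p$ is an open embedding.
\item Every fibre of $\p\to\Spec R=\fa/W$ contains an element $x$ with $\dim\Ad(K)x=m$ and $\dim \Ad(G)x=2m$.
\item A subset of $\g$ on which all of $\C[\g]^G$ is constant meets only finitely many adjoint orbits. All adjoint orbits have even dimension.
\end{enumerate}
\end{proposition}

\subsection{The Nilpotent Orbit of a Symmetric Space}
Let $h\in\fa_\R$ be the element on which all simple restricted roots take the value $2$. Put $Y_0:=G\times_Q\n\cong T^*(G/Q)$.

\begin{lemma}\label{lem:orbit}
There is a nilpotent orbit $\Orb\subset\g$ whose $\mathfrak{sl}_2$-triples have semisimple element conjugate to $h$. The map $Y_0\to\g$, $[g,y]\mapsto\Ad(g)y$, is proper and birational onto $\overline{\Orb}$.
\end{lemma}
\begin{proof}
For each simple restricted root $\gamma_i$ choose a real root vector $E_i$, and a multiple $F_i$ of $\theta E_i$ with $[E_i,F_i]=\gamma_i^\vee\in\fa_\R$. For $i\neq j$ we have $[E_i,F_j]=0$, because $\gamma_i-\gamma_j$ is not a root. Write $h=\sum c_i\gamma_i^\vee$. Then $e:=\sum E_i$, $h$ and $\sum c_iF_i$ form an $\mathfrak{sl}_2$-triple, and we let $\Orb$ be the orbit of $e$.

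The eigenvalues of $\ad h$ are even, and the sum of the positive eigenspaces is $\n$. Hence $Q$ is the Jacobson--Morozov parabolic of $e$. It therefore contains the stabilizer of $e$, and $\Ad(Q)e$ is dense in $\n$. This gives birationality. The map is proper since $Y_0$ is closed in $G/Q\times\g$.
\end{proof}

Consequently the graded algebra
\[
C:=\C[Y_0]=\bigoplus_d H^0(G/Q,S^d\n^*)
\]
is the normalization of $\C[\overline{\Orb}]$. Here and below a $Q$-module also stands for the associated bundle over $G/Q$. The canonical bundle of $Y_0$ is trivial and $\overline{\Orb}$ is affine, so the Grauert--Riemenschneider theorem \cite{GR70} gives
\begin{equation}\label{eq:vanishing}
H^i(G/Q,S^d\n^*)=0\qquad\text{for all } i>0,\ d\geq 0 .
\end{equation}

We shall use the following normality theorems.

\begin{proposition}\label{prop:normal}
The closure of a nilpotent orbit in $\g$ is normal in each of the following cases:
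\begin{enumerate}[(i)]
\item the orbit is regular \cite{Kos63};
\item $\g$ is of type $A$ \cite{KP79};
\item $\g$ is orthogonal and the partition of the orbit has only one part larger than $1$, or $\g$ is symplectic and the partition has two parts \cite{KP82};
\item the orbit is the Richardson orbit of a parabolic whose Levi factor has pairwise orthogonal short simple roots, all roots counting as short if $\g$ is simply laced \cite{Bro94}.
\end{enumerate}
\end{proposition}

Item (iii) is a special case of the criterion of Kraft and Procesi. For a partition which is not very even, non-normality requires a minimal degeneration that becomes the orthogonal degeneration $(2k,2k)>(2k-1,2k-1,1,1)$ after common leading rows and columns are erased. This forces a repeated part larger than $1$. In the symplectic case at least one column must be erased, which forces at least four parts.

\section{The Modified Connection and Duality}\label{sec:connection}

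In this section we turn the Killing equation into an algebraic condition. Let $(V,\pi)$ be a finite-dimensional $G$-module. Sections of $E:=G_0\times_{K_0}V$ are $K_0$-equivariant maps $s\colon G_0\to V$, and the canonical connection is $(\nabla_xs)(g)=\frac{d}{dt}\big|_0s(g\exp tx)$. We consider the \emph{modified connection}
\[
\widehat\nabla_x:=\nabla_x+\pi(x).
\]
It is flat, because the trivialization $[g,v]\mapsto\pi(g)v$ of $E$ takes it to the trivial connection. The parallel sections of $E^*$ are $g\mapsto\xi\circ\pi(g)$, $\xi\in V^*$. We pair them with the following objects.

\begin{definition}
Let $\M_d(V)$ be the space of $K$-equivariant homogeneous polynomial maps $v\colon\p\to V$ of degree $d$ such that
\begin{equation}\label{eq:algebraic}
\pi(x)v(x)=0\qquad\text{for all } x\in\p .
\end{equation}
\end{definition}

\begin{proposition}\label{prop:frobenius}
The formula
\begin{equation}\label{eq:pairing}
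F_{\xi,v}[g,x]:=\langle\xi,\pi(g)v(x)\rangle
\end{equation}
defines an isomorphism $\M_d(V)\cong\Hom_G(V^*,\K_d)$. In particular the functions \eqref{eq:pairing} span $\K_d$.
\end{proposition}
\begin{proof}
The finite-dimensional $G_0$-module $\K_d$ is a $\g$-module, hence a completely reducible $G$-module. Let $\Phi$ be a $G_0$-equivariant map from $V^*$ to the symmetric tensor fields of degree $d$. Define $v$ by $\langle\xi,v(x)\rangle=\Phi(\xi)[1,x]$. Then $v$ is $K_0$-equivariant and $\Phi(\xi)=F_{\xi,v}$. Conversely, every $K_0$-equivariant $v$ defines such a $\Phi$. As $K_0$ and $K$ are connected, equivariance on $\p_0$ under $K_0$ is the same as equivariance on $\p$ under $K$.

Along a geodesic $v$ is $\nabla$-parallel, so its $\widehat\nabla$-derivative is $\pi(x)v(x)$. Explicitly,
\[
\frac{d}{dt}\Big|_0F_{\xi,v}[g\exp(tx),x]=\langle\xi,\pi(g)\pi(x)v(x)\rangle .
\]
This vanishes for all $\xi,g,x$ if and only if \eqref{eq:algebraic} holds.
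\end{proof}

Let $T:=G\times_K\p$. This is a smooth affine variety, with the equivariant map $\mu\colon T\to\g$, $\mu[g,x]=\Ad(g)x$.

\begin{theorem}\label{thm:duality}
Restriction along $TX\to T$ identifies $\K$ with the algebra of regular functions on $T$ which are invariant under $[g,x]\mapsto[g\exp(tx),x]$, and it identifies $\D$ with $\mu^*\C[\g]$. In particular the graded algebras $\D\subseteq\K$ are unchanged when any irreducible factor of $X$ is replaced by its dual.
\end{theorem}
\begin{proof}
The proof of Proposition \ref{prop:frobenius} applies equally to regular functions on $T$. It shows that the multiplicity space of $V^*$ in the flow-invariant functions of degree $d$ is again $\M_d(V)$. Hence restriction is bijective on every isotypic component. The statement about $\D$ follows from the description of $\K_1$. Finally, $T$ and $\mu$ depend only on the complex pair $(\g,\kk)$.
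\end{proof}

We use these identifications from now on.

\section{The Algebra of Killing Tensors}\label{sec:algebra}

The goal of this section is the following description of $\K$.

\begin{theorem}\label{thm:structure}
Let $X$ be a simply-connected symmetric space without Euclidean factor.
\begin{enumerate}[(i)]
\item $\K$ is the integral closure of $\D$ in its field of fractions, and is a finite $\D$-module.
\item There is a graded $G$-submodule $H\subseteq\K$ such that multiplication $R\otimes H\to\K$ is bijective. Moreover $\K/R_+\K\cong C$ as graded $G$-algebras, and the image of $\D$ in this quotient is $\C[\overline{\Orb}]$.
\item With $k$ running through $\mathbb{Z}_{\geq0}^{\Delta(\n)}$ and $|k|=\sum_\beta k_\beta$, we have
\[
\sum_d\dim(\K_d)\,t^d=\prod_{i=1}^r\frac1{1-t^{d_i}}\ \sum_kt^{|k|}\prod_{\alpha>0}\frac{\langle\rho+\sum_\beta k_\beta\beta,\alpha\rangle}{\langle\rho,\alpha\rangle}.
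\]
\item The algebra $\K$ is generated by tensors of degree at most $\dim X$.
\end{enumerate}
\end{theorem}

The proof occupies the next three subsections. We compare $T$ with the vector bundle
\[
Y:=G\times_Q(\fa\oplus\n),\qquad B:=\C[Y].
\]
Since $[\q,\fa\oplus\n]\subseteq\n$, the projection to $\fa$ defines a map $Y\to\fa$. Its fibres $Y_a=G\times_Q(a+\n)$ are irreducible of dimension $2m$, and the fibre over $0$ is $Y_0$.

\subsection{A Common Model for the Two Algebras}
Put $\Omega:=G/L\times\fa^{\reg}$. An element of $W$ represented by $n\in N_K(\fa)$ acts on $\Omega$ by
\[
(gL,a)\longmapsto(gn^{-1}L,\Ad(n)a).
\]
For $a\in\fa^{\reg}$ the group $\exp(\n)$ acts simply transitively on $a+\n$. Hence $(gL,a)\mapsto[g,a]$ identifies $\Omega$ with an open subset of $Y$, and $B\subseteq\C[\Omega]$. The Killing tensors lie in the same ring.

\begin{lemma}\label{lem:restrict}
Sending $F$ to the function $(gL,a)\mapsto F[g,a]$ defines an embedding $\K\subseteq\C[\Omega]^W$.
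\end{lemma}
\begin{proof}
Let $v\in\M_d(V)$. If no non-zero $\fa$-weight of $V$ vanishes at $a\in\fa$, then \eqref{eq:algebraic} says that $v(a)$ is annihilated by all of $\fa$. By continuity this holds for every $a\in\fa$. By equivariance $v(a)$ is also fixed by $Z_K(\fa)$, so it is fixed by $L$. Thus $F_{\xi,v}[g,a]$ depends only on $gL$ and $a$. It is $W$-invariant because $[gn^{-1},\Ad(n)a]=[g,a]$ in $T$. Injectivity follows from Proposition \ref{prop:KR}(ii).
\end{proof}

Under this embedding $R$ becomes $\C[\fa]^W$, and $\D$ consists of the functions $P(\Ad(g)a)$ with $P\in\C[\g]$.

\begin{lemma}\label{lem:closure}
The field of fractions of $\D$ is $\C(\Omega)^W$. The algebra $B$ is a finite $\D$-module and is the integral closure of $\D$ in $\C(\Omega)$. In particular $B$ is $W$-stable.
\end{lemma}
\begin{proof}
Let $W_G$ be the Weyl group of $(\g,\h)$. The closed positive chamber of $\fa_\R$ lies in the closed positive chamber for $W_G$. Hence two elements of $\fa_\R$ which are $W_G$-conjugate are $W$-conjugate. If $u\in W_G$ preserves $\fa$, it preserves $\fa_\R$, which is therefore the union of the subspaces $\ker(u-w)$, $w\in W$. So $u$ acts on $\fa$ as an element of $W$. If $u$ does not preserve $\fa$, then $ua\notin\fa$ for generic $a\in\fa$.

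It follows that for generic $a$ the adjoint orbit of $a$ meets $\fa$ exactly in $Wa$. The stabilizer of $a$ is $L$, so the generic fibres of $\Omega\to\g$, $(gL,a)\mapsto\Ad(g)a$, are $W$-orbits. This proves the first claim.

The map $Y\to\g$, $[g,y]\mapsto\Ad(g)y$, extends $\Omega\to\g$. It is proper, since $Y$ is closed in $G/Q\times\g$. Hence $B$ is finite over $\D$. Conversely, a rational function on the smooth variety $Y$ which is integral over $\D$ is regular.
\end{proof}

\subsection{Identification of the Killing Tensors}
By Lemma \ref{lem:closure}, $B^W$ is the integral closure of $\D$ in its field of fractions, and is finite over $\D$. Part (i) of Theorem \ref{thm:structure} is therefore a consequence of the next statement.

\begin{proposition}\label{prop:identify}
We have $\K=B^W$.
\end{proposition}
\begin{proof}
An element of $B^W$ defines a regular function on the open subset $G\times_{N_K(\fa)}\fa^{\reg}$ of $T$. This function is flow-invariant, because $\exp(ta)\in L$. It is integral over $\D\subseteq\C[T]$, so it extends to the smooth variety $T$. Thus $B^W\subseteq\K$.

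Let $N:=\Spec B^W$, a normal variety of dimension $2m+r$. The inclusion just proved gives a dominant $G$-map $\phi\colon T\to N$. The inclusions $\D,R\subseteq B^W$ give a finite $G$-map $N\to\g$ and a map $N\to\fa/W$. We claim that
\begin{equation}\label{eq:codim}
\dim\big(N\setminus\phi(T)\big)\leq\dim N-2 .
\end{equation}

Fix $a\in\fa$, and let $N_a$ be the fibre of $N$ over the class of $a$. The map $Y\to\Spec B$ is proper and dominant, hence surjective, and $N=(\Spec B)/W$. Every point of $N_a$ therefore lifts to a point of $\Spec B$ over $a$, and then to $Y_a$. So $N_a$ is the image of $Y_a$, and it is irreducible of dimension at most $2m$.

The image of $N_a$ in $\g$ is $\Ad(G)(a+\n)$. The invariant polynomials are constant on this set, because $\Ad(\exp th)(a+y)\to a$ as $t\to-\infty$ for $y\in\n$. By Proposition \ref{prop:KR}(iv) and the finiteness of $N\to\g$, the fibre $N_a$ is a finite union of $G$-orbits of even dimension. By Proposition \ref{prop:KR}(iii), $\phi(T)$ contains an orbit of dimension $2m$ in $N_a$. This orbit is dense in $N_a$, and all others have dimension at most $2m-2$. Since $\phi(T)$ is constructible, \eqref{eq:codim} follows by letting $a$ vary.

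Now let $F\in\K$. By Lemmas \ref{lem:restrict} and \ref{lem:closure}, $F=\phi^*f$ for a rational function $f$ on $N$. Suppose that $f$ has a pole along a prime divisor. At a general point $y$ of this divisor $1/f$ is regular and vanishes. By \eqref{eq:codim} we may take $y=\phi(z)$ with $z\in T$. Evaluating $F\cdot\phi^*(1/f)=1$ at $z$ gives a contradiction. Hence $f$ has no poles, and $f\in B^W$ by normality.
\end{proof}

\subsection{Reduction Modulo the Parallel Tensors}
We now use the vanishing \eqref{eq:vanishing} to finish the proof.

\begin{proof}[Proof of Theorem \ref{thm:structure}(ii) and (iii)]
The annihilator $\fa^*$ of $\n$ in $(\fa\oplus\n)^*$ is a trivial $Q$-submodule. Its powers define a finite filtration of $S^d(\fa\oplus\n)^*$, with quotients $S^j\fa^*\otimes S^{d-j}\n^*$. By \eqref{eq:vanishing} these have no higher cohomology. Therefore
\[
B=\bigoplus_dH^0\big(G/Q,S^d(\fa\oplus\n)^*\big)
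\]
has a filtration, finite in each degree, with associated graded algebra $\C[\fa]\otimes C$. In particular the restriction $B\to C$ is surjective. For any graded subspace $H\subseteq B$ mapping bijectively to $C$, multiplication
\begin{equation}\label{eq:free}
\C[\fa]\otimes H\longrightarrow B
\end{equation}
is bijective, since it is so on the associated graded spaces.

The kernel of $B\to C$ is thus $\fa^*B$, which is $W$-stable. So $W$ acts on $C$ by algebra automorphisms which fix $\C[\overline{\Orb}]$. By Lemma \ref{lem:orbit} these two rings have the same field of fractions, and hence $W$ acts trivially on $C$. The actions of $G$ and $W$ commute and preserve degrees, so we may choose $H$ to be a graded $G$-submodule of $B^W$. Taking $W$-invariants in \eqref{eq:free} gives $\K=R\otimes H$. Restriction to $Y_0$ then induces $\K/R_+\K\cong C$, which proves (ii).

By \eqref{eq:vanishing}, $\dim C_d$ is the Euler characteristic of $S^d\n^*$. We pull this bundle back to the full flag variety and filter it by line bundles, one for each $k$ with $|k|=d$. By Bott's theorem \cite{Bot57}, the Euler characteristic of the line bundle for $k$ is the value of Weyl's dimension polynomial at $\sum k_\beta\beta$. Together with (ii) this gives (iii).
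\end{proof}

For the last part, and again in \S\ref{sec:quadratic}, we need the generators of $C$ as a module.

\begin{lemma}\label{lem:generators}
The degree $d$ part of $C/\C[\g]_+C$ is isomorphic to $H^d(G/Q,\Lambda^d\q)$ as a $G$-module.
\end{lemma}
\begin{proof}
The space $Y_0$ is a subbundle of $G/Q\times\g$, with annihilator $(\g/\n)^*\cong\q$. By \eqref{eq:vanishing} and the Kempf--Lascoux--Weyman theorem \cite[Thm.\ 5.1.2]{Wey03}, the $i$-th term of the equivariant minimal free resolution of $C$ over $\C[\g]$ is
\[
\bigoplus_jH^j(G/Q,\Lambda^{i+j}\q)\otimes\C[\g](-i-j).
\]
The case $i=0$ is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}(iv)]
By Lemma \ref{lem:generators}, $C$ is generated over $\C[\g]$ in degrees at most $\dim G/Q=m$. By (ii) and induction on the degree, $\K$ is generated by $\K_1$, by $R$, and by tensors of degree at most $m$. The group $W$ contains at most $m$ reflections, so $d_i\leq m+1\leq\dim X$.
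\end{proof}

\begin{remark}
For $X=S^3$ we have $\g=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, and the series in (iii) is
\[
\frac1{1-t^2}\sum_{k,l\geq0}(2k+1)(2l+1)t^{k+l}=\frac{1-t^2}{(1-t)^6}.
\]
This is the classical answer: six Killing fields subject to the Pl\"ucker relation.
\end{remark}

\section{Spaces with Indecomposable Killing Tensors}\label{sec:classification}

We can now state the classification. We write $R\D$ for the algebra generated by the parallel tensors and the Killing vector fields.

\begin{theorem}\label{thm:classification}
For a simply-connected symmetric space $X$ without Euclidean factor, the following are equivalent:
\begin{enumerate}[(i)]
\item every Killing tensor on $X$ is decomposable;
\item $\K=R\D$;
\item the variety $\overline{\Orb}$ is normal;
\item no irreducible factor of $X$ is, up to scale and duality, one of
\begin{gather*}
\Sp(p+q)/\Sp(p)\Sp(q)\quad(p\geq1,\ q\geq p+2),\qquad F_4/\mathrm{Spin}(9),\\
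E_6/\mathrm{Spin}(10)\mathrm{U}(1),\qquad E_6/F_4,\qquad E_7/E_6\mathrm{U}(1),\qquad E_8/E_7\Sp(1).
\end{gather*}
\end{enumerate}
\end{theorem}

In Cartan's notation the spaces in (iv) are CII, FII, EIII, EIV, EVII and EIX. We first prove that (i)--(iii) are equivalent. We then exhibit indecomposable tensors on the listed spaces, and check normality for all others.

\subsection{The Normality Criterion}
Let $I\subseteq R$ be the algebra of restrictions to $\p$ of elements of $\C[\g]^G$. Clearly $I\subseteq\D$.

\begin{lemma}\label{lem:lift}
Let $v\in\M_d(V)$, and suppose that $F_{\xi,v}\in R\D$ for all $\xi$. Then $v=\sum_jr_j\Phi_j|_\p$ with $r_j\in R$ and $G$-equivariant polynomial maps $\Phi_j\colon\g\to V$.
\end{lemma}
\begin{proof}
By complete reducibility, the $G$-map $V^*\to R\D$ defined by $v$ lifts through the surjection $R\otimes\C[\g]\to R\D$. Now evaluate at $[1,x]$.
\end{proof}

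\begin{lemma}\label{lem:gradient}
Let $\varphi\in R$ be homogeneous of degree $d>0$. Its $b$-gradient $v\colon\p\to\p\subseteq\g$ lies in $\M_{d-1}(\g)$. If all the tensors $F_{\xi,v}$ lie in $R\D$, then $\varphi\in RI_+$.
\end{lemma}
\begin{proof}
For $z\in\kk$, invariance of $\varphi$ gives $0=b(v(x),[z,x])=b(z,[x,v(x)])$. Since $[x,v(x)]\in\kk$, this proves \eqref{eq:algebraic}. Under the further hypothesis, Lemma \ref{lem:lift} and Euler's identity give
\[
d\cdot\varphi(x)=b(v(x),x)=\sum_jr_j(x)\,b(\Phi_j(x),x).
\]
Each $b(\Phi_j(x),x)$ is a $G$-invariant polynomial on $\g$ which vanishes at $0$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Conditions (i), (ii) and (iii) of Theorem \ref{thm:classification} are equivalent.
\end{proposition}
\begin{proof}
By induction on the degree, $\K=R\D$ if and only if $\D$ maps onto $\K/R_+\K$. By Theorem \ref{thm:structure}(ii) this means $\C[\overline{\Orb}]=C$, which is normality. So (ii) and (iii) are equivalent, and (i) obviously implies (ii). If (ii) holds, Lemma \ref{lem:gradient} gives $R_+=RI_+$. Another induction on the degree yields $R=I\subseteq\D$, and hence $\K=\D$.
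\end{proof}

\subsection{Construction of Indecomposable Tensors}
On $F_4/\mathrm{Spin}(9)=\mathbb{OP}^2$, indecomposable quadratic Killing tensors were found in \cite{MN24}. The next two propositions cover the remaining spaces in the list.

\begin{proposition}\label{prop:E}
The spaces EIII, EIV, EVII and EIX carry indecomposable Killing tensors of degrees $3$, $2$, $3$ and $5$ respectively.
\end{proposition}
\begin{proof}
The degrees of the basic invariants are given in Table \ref{tab:degrees}. In each row $R$ has a basic invariant $\varphi$ of degree $d$, while the only basic invariant of $\g$ of degree at most $d$ is the quadratic one. An element of $RI_+$ of degree $d$ is therefore divisible by the quadratic invariant. As $R$ is a polynomial algebra, $\varphi\notin RI_+$. By Lemma \ref{lem:gradient}, the gradient of $\varphi$ defines a Killing tensor of degree $d-1$ which is not in $R\D$.
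\end{proof}

\begin{table}[h]
\centering
\begin{tabular}{|l||l|l|l|l|}
\hline
Space & Restricted roots & Degrees for $R$ & Degrees for $\g$ & $d$\\
\hline\hline
EIII & $BC_2$ & $2,4$ & $2,5,6,8,9,12$ & $4$\\
EIV & $A_2$ & $2,3$ & $2,5,6,8,9,12$ & $3$\\
EVII & $C_3$ & $2,4,6$ & $2,6,8,10,12,14,18$ & $4$\\
EIX & $F_4$ & $2,6,8,12$ & $2,8,12,14,18,20,24,30$ & $6$\\
\hline
\end{tabular}
\caption{Basic Invariants of Four Exceptional Spaces}\label{tab:degrees}
\end{table}

\begin{proposition}\label{prop:CII}
If $p\geq 1$ and $q\geq p+2$, then $\Sp(p+q)/\Sp(p)\Sp(q)$ carries indecomposable Killing tensors of degree $2p$.
\end{proposition}
\begin{proof}
Let $U=U'\oplus U''$ be an orthogonal sum of complex symplectic spaces of dimensions $2p$ and $2q$. Then $G=\Sp(U)$, $K=\Sp(U')\times\Sp(U'')$, and $\p$ consists of the elements of $\g$ which exchange $U'$ and $U''$.

There is an orthogonal decomposition $U=U_0\oplus U_1\oplus\dots\oplus U_p$ adapted to $\fa$. Here $U_0\subseteq U''$ has dimension $2(q-p)\geq4$, and for $i\geq1$ the space $U_i$ is the sum of a plane in $U'$ and a plane in $U''$. An element $a=(a_1,\dots,a_p)\in\fa$ vanishes on $U_0$. On $U_i$ it acts as $a_i$ times a fixed involution exchanging the two planes. Let $\omega_i\in\Lambda^2U_i$ be the bivector inverse to the symplectic form, and put $a_0:=0$.

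Choose a generator $\nu$ of $\Lambda^{2p}U'$. The map $x\mapsto\nu\wedge(\Lambda^{2p}x)\nu\in\Lambda^{4p}U$ is $K$-equivariant of degree $2p$. Its value at $a$ is $a_1^2\cdots a_p^2$ times a fixed volume element of $U_1\oplus\dots\oplus U_p$. The symplectic star operator sends this volume element to a non-zero multiple of $\omega_0^{q-p}$. Contracting $q-p-2$ times with the symplectic form and rescaling, we obtain a $K$-equivariant map $v\colon\p\to\Lambda^4U$ of degree $2p$ with
\[
v(a)=a_1^2\cdots a_p^2\ \omega_0\wedge\omega_0 .
\]
Condition \eqref{eq:algebraic} holds on $\fa$, and hence on $\p$ by Proposition \ref{prop:KR}(ii).

Suppose that all the tensors $F_{\xi,v}$ are decomposable. Let $\beta_j(x)\in\Lambda^2U$ be the bivector corresponding to the endomorphism $x^{2j}$. Odd powers of $x$ correspond to symmetric tensors. By the first fundamental theorem for $\Sp(U)$ \cite{Pro76}, the equivariant polynomial maps $\g\to\Lambda^4U$ are therefore spanned over $\C[\g]^G$ by the $\beta_j\wedge\beta_k$. Lemma \ref{lem:lift} gives
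\[
v=\sum_{j,k\geq0}r_{jk}\,\beta_j\wedge\beta_k,\qquad r_{jk}=r_{kj}\in R .
\]
Put $S(s,t):=\sum r_{jk}s^jt^k\in\C[\fa][s,t]$. Since $\beta_j(a)=\sum_{i=0}^pa_i^{2j}\omega_i$, with $0^0=1$, we get
\[
v(a)=\sum_{i,l=0}^pS(a_i^2,a_l^2)\,\omega_i\wedge\omega_l .
\]
All $U_i$ have dimension at least $4$, so the $\omega_i\wedge\omega_l$ with $i\leq l$ are linearly independent. Hence $S(0,0)=a_1^2\cdots a_p^2$ and $S(a_1^2,0)=S(a_1^2,a_1^2)=0$. It follows that
\[
a_1^2\cdots a_p^2=S(a_1^2,a_1^2)-2S(a_1^2,0)+S(0,0)=\sum_{j,k\geq1}r_{jk}\,a_1^{2j+2k}.
\]
The right hand side is divisible by $a_1^4$ and the left hand side is not, a contradiction.
\end{proof}

\subsection{The Remaining Spaces}
It remains to verify normality off the list.

\begin{proof}[Proof of Theorem \ref{thm:classification}]
The variety $\overline{\Orb}$ is the product of the varieties attached to the irreducible factors, and a product is normal if and only if its factors are. By Proposition \ref{prop:criterion} we may thus assume that $X$ is irreducible. The listed spaces carry indecomposable tensors by the previous subsection and Theorem \ref{thm:duality}. For the others we go through Cartan's classification of $\g_\R$.
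\begin{enumerate}[(a)]
\item If there are no black roots, then $\Orb$ is regular and Proposition \ref{prop:normal}(i) applies. This covers the complex simple Lie algebras, that is, the duals of the compact simple Lie groups. It also covers CI, EI, EII, EV, EVIII, FI, G, and $\mathfrak{so}(p,q)$ with $|p-q|\leq2$.
\item For AI, AII and AIII we use Proposition \ref{prop:normal}(ii).
\item For $\mathfrak{so}(p,q)$ with $q\geq p+3$, the non-zero eigenvalues of $h$ on $\C^{p+q}$ are $\pm2,\pm4,\dots,\pm2p$, and they are simple. The partition of $\Orb$ is $(2p+1,1^{q-p-1})$, so Proposition \ref{prop:normal}(iii) applies.
\item For $\mathfrak{sp}(p,p)$ the eigenvalues of $h$ on the standard module are $\pm1,\pm3,\dots,\pm(2p-1)$. For $\mathfrak{sp}(p,p+1)$ they are $0,\pm2,\dots,\pm2p$. Each has multiplicity two. The partitions are $(2p,2p)$ and $(2p+1,2p+1)$, and Proposition \ref{prop:normal}(iii) applies again.
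\item For DIII and EVI the algebra $\g$ is simply laced and no two black nodes of the Satake diagram are adjacent. By Lemma \ref{lem:orbit}, $\Orb$ is the Richardson orbit of $Q$. Hence Proposition \ref{prop:normal}(iv) applies.
\end{enumerate}
This exhausts the irreducible symmetric spaces.
\end{proof}

\section{The Special Case of Degree 2}\label{sec:quadratic}

Quadratic Killing tensors have received the most attention, because of their role in the separation of variables. In this degree the list of exceptions becomes much shorter.

\begin{theorem}\label{thm:quadratic}
An irreducible simply-connected symmetric space of compact or non-compact type carries an indecomposable quadratic Killing tensor if and only if it is, up to scale and duality, $\mathbb{HP}^n$ with $n\geq3$, $\mathbb{OP}^2$ or $E_6/F_4$.
\end{theorem}

The proof rests on a restriction which follows from Bott's theorem. We write $w\cdot\lambda:=w(\lambda+\rho)-\rho$ for $w\in W_G$.

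\begin{lemma}\label{lem:bott}
Suppose that $\g$ is simple and $\K_2\neq\D_2$. Then there are a non-zero dominant weight $\lambda$ in the root lattice and an element $w\in W_G$ of length $2$ such that every white simple root has coefficient at most $0$ in $w\cdot\lambda$. Moreover, the reflection in each white simple root occurs in a reduced expression of $w$.
\end{lemma}
\begin{proof}
We have $R_1=0$, and $R_2$ is spanned by the metric, which lies in $I\subseteq\D$. Also $\K_1=\D_1$. By Theorem \ref{thm:structure}(ii) and Lemma \ref{lem:generators} it follows that
\[
\K_2/\D_2\cong\big(C/\C[\g]_+C\big)_2\cong H^2(G/Q,\Lambda^2\q).
\]
This module is a quotient of $C_2$. It contains no trivial summand, since $G$ has a dense orbit in $Y_0$.

Pull $\Lambda^2\q$ back to the full flag variety and filter it by line bundles. By Bott's theorem, an irreducible constituent of $H^2$ is dual to a module of highest weight $\lambda$, where $-w\cdot\lambda$ is a weight of $\Lambda^2\q$ and $w$ has length $2$. In particular $\lambda$ is non-zero and lies in the root lattice. All weights of $\q$ have non-negative coefficients at the white simple roots, which proves the first statement.

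As $\g$ is simple, all coefficients of $\lambda$ are positive. Applying $w$ changes only the coefficients of those simple roots whose reflections occur in $w$. This proves the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quadratic}]
Existence follows from Proposition \ref{prop:CII} with $p=1$, from \cite{MN24}, and from Proposition \ref{prop:E}.

By Theorem \ref{thm:classification}, it remains to exclude EIII, EVII, EIX, and CII with $p\geq2$, $q\geq p+2$. Lemma \ref{lem:bott} allows at most two white roots. The Satake diagrams of EIII, EVII and EIX have $3$, $3$ and $4$ white nodes. That of CII has the $p$ white nodes $\alpha_2,\alpha_4,\dots,\alpha_{2p}$. Only CII with $p=2$ is left, and in that case $w=s_2s_4$.

Use the standard coordinates for the root system $C_{q+2}$. Then $\lambda_1\geq\lambda_2\geq\dots\geq0$ are integers with positive even sum, and
\[
w\cdot\lambda=(\lambda_1,\ \lambda_3-1,\ \lambda_2+1,\ \lambda_5-1,\ \lambda_4+1,\ \lambda_6,\dots).
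\]
The coefficient of $\alpha_4$ is the sum of the first four entries, so $\lambda_1+\lambda_2+\lambda_3+\lambda_5\leq1$. This forces $\lambda=(1,0,\dots,0)$, whose sum is odd, a contradiction.
\end{proof}

\begin{remark}
Comparing Theorems \ref{thm:classification} and \ref{thm:quadratic}, we see that decomposability cannot be tested in degree $2$. On EIII, EVII, EIX and the quaternionic Grassmannians with $p\geq2$, $q\geq p+2$, all quadratic Killing tensors are decomposable, yet hidden symmetries of higher degree exist. The lowest degree in which they occur on EIII and EVII is exactly $3$, by Proposition \ref{prop:E}.
\end{remark}

\end{document}
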